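\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fav}{\operatorname{Fav}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbb E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}

\begin{document}
\title[Length of projections of self-conformal sets]{Length of projections of self-conformal sets at the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a non-linear self-conformal Cantor set of dimension one in the plane. We prove that almost every orthogonal projection of its $\delta$-neighbourhood has length asymptotic to $\pi\mathcal H^1(K)/(D\log(1/\delta))$, where $D$ is the order-two density of $K$. The same holds on average, which gives the exact asymptotics of the Favard length. The mass met by a random line that hits the neighbourhood is asymptotically exponentially distributed. An upper bound of order $1/\log(1/\delta)$ holds for every projection, every non-singular $C^2$ image and every pinned distance set. The results apply to hyperbolic Cantor Julia sets and Schottky limit sets of dimension one.
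\end{abstract}

\maketitle

\section{Introduction}
Identify $\mathbb R^2$ with $\mathbb C$, put $\pi_\theta(z)=\re(e^{-\ii\theta}z)$, and write $|E|$ for the length of $E\subset\mathbb R$. Marstrand \cite{Mar} proved that a Borel set $K$ satisfies
\[
\dim_H\pi_\theta K=\min\{1,\dim_HK\}\quad\text{for almost every }\theta,
\]
and that $|\pi_\theta K|>0$ for almost every $\theta$ if $\dim_HK>1$. For sets generated by a dynamical system with enough rotation, the dimension formula holds in every direction. See Hochman and Shmerkin \cite{HS} and Falconer and Jin \cite{FJ} for the self-similar case, and Bruce and Jin \cite{BJ} for the self-conformal case. Above dimension one, Algom, Rodriguez Hertz and Wang \cite{ARW2} recently proved that all projections of non-linear planar self-conformal measures are absolutely continuous. Jin and Sahlsten \cite{JS} obtained a counterpart for self-similar measures in $\mathbb R^d$, $d\ge3$.

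This paper treats dimension exactly one. In the setting of \cite{BJ} every projection then has dimension one, while for a Cantor set Besicovitch's theorem says that almost every projection has length zero. The natural measure of size is therefore the length of the projections of the closed $\delta$-neighbourhood $K(\delta)$. Its integral
\[
\Fav(K(\delta))=\int_0^\pi|\pi_\theta K(\delta)|\,d\theta
\]
is the \emph{Favard length}, or Buffon needle probability. Put $n=\log(1/\delta)$. Mattila \cite{Mat} proved the lower bound $c/n$, and Peres and Solomyak \cite{PS} asked for the true rate. For the four-corner Cantor set, Nazarov, Peres and Volberg \cite{NPV} proved an upper bound $n^{-c}$, and Bateman and Volberg \cite{BaV} proved the lower bound $c(\log n)/n$. Other self-similar sets are treated in \cite{BLV,BoV,Ero}, and nearly sharp bounds for certain ones appear in \cite{JMMR}. See \cite{Dab} for general Ahlfors regular sets and \cite{LMT} for non-linear projections. For several \emph{random} Cantor sets the expected Favard length has order $1/n$ \cite{PS,VV,Zh}. The closest earlier result is due to Chang, Shmerkin and Suomala \cite{CSS}, who proved that $n\Fav(K(\delta))$ converges almost surely for a class of random grid fractals and identified the limit. We prove the corresponding statement for every non-linear self-conformal Cantor set. To our knowledge, a positive finite limit was not known for any dynamically defined deterministic set.

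In the random models, the pieces met by a line form a critical branching process, and the limit comes from Kolmogorov's estimate for its survival probability. For a deterministic set, all these pieces are controlled by the two parameters of the line, so their independence is not available. We view the mass near a random line as a martingale indexed by the scale. Non-linearity makes the small-scale pictures of $K$ invariant in law under rotation, up to a power error. From this we deduce that the conditional variance of the martingale is proportional to its value. To exclude large jumps we need only that \emph{two} distant clusters behave independently, and this is a change of variables in the space of lines. The martingale then behaves like Feller's branching diffusion.

We work with Markov systems. A graph with one vertex gives an iterated function system as in \cite{BJ}. Let $\Lambda$ be the edge set of a finite directed graph with primitive adjacency matrix, and let $a\in\Lambda$ run from the vertex $a^-$ to the vertex $a^+$.
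\begin{itemize}
\item[(A0)] Each vertex $j$ carries a bounded convex open set $U_j\subset\mathbb C$. Each edge $a$ carries an injective holomorphic map $f_a:U_{a^+}\to U_{a^-}$ whose image has compact closure in $U_{a^-}$, and $|f_a'|\le r^*<1$.
\end{itemize}
There are unique non-empty compact sets $K_j\subset U_j$ with $K_j=\bigcup_{a^-=j}f_a(K_{a^+})$. Put $K=\bigcup_jK_j$. We assume strong separation, critical dimension and non-linearity:
\begin{itemize}
\item[(A1)] The sets $f_a(K_{a^+})$, $a\in\Lambda$, are pairwise disjoint, and $\dim_HK=1$.
\item[(A2)] There are no holomorphic functions $g_j$ on $U_j$, with nowhere vanishing derivatives, such that $g_{a^-}\circ f_a$ is an affine function of $g_{a^+}$ for every $a\in\Lambda$.
\end{itemize}
Let $\mu$ be the restriction of $\mathcal H^1$ to $K$. Its \emph{order-two density}
\begin{equation}\label{eq:D}
D=\lim_{L\to\infty}\frac1L\int_0^L\frac{\mu(B(x,e^{-s}))}{2e^{-s}}\,ds
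\end{equation}
exists for $\mu$-almost every $x$ and is a positive finite constant; see \cite{BF,Fal} and Lemma \ref{lem:density}. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume (A0), (A1) and (A2). Then
\[
\lim_{\delta\to0}\log(1/\delta)\,|\pi_\theta K(\delta)|=\frac{\pi\,\mathcal H^1(K)}{D}\quad\text{for almost every }\theta,
\]
and
\[
\lim_{\delta\to0}\log(1/\delta)\Fav(K(\delta))=\frac{\pi^2\,\mathcal H^1(K)}{D}.
\]
\end{theorem}

We also obtain the analogue of Yaglom's limit law for branching processes. Let
\[
Z_\delta(\theta,t)=\frac{1}{2\delta}\,\mu\{x:|\pi_\theta x-t|\le\delta\}.
\]

\begin{theorem}\label{thm:yaglom}
Assume (A0), (A1) and (A2). Choose $(\theta,t)$ uniformly among the lines $\{\pi_\theta=t\}$ that meet $K(\delta)$. As $\delta\to0$, the random variable $Z_\delta(\theta,t)/\log(1/\delta)$ converges in law to the exponential distribution with mean $D/\pi$.
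\end{theorem}

The upper bound has no exceptional directions, and it extends to curved projections.

\begin{theorem}\label{thm:all}
Assume (A0), (A1) and (A2). If $h$ is a real $C^2$ function near $K$ whose gradient does not vanish on $K$, then
\[
|h(K)(\delta)|\le\frac{C}{\log(1/\delta)}\qquad(0<\delta\le1/2).
\]
A single constant $C$ works for all the projections $h=\pi_\theta$.
\end{theorem}

Under the hypotheses of \cite{BJ}, the pinned distance sets of such a set have dimension one. The next statement shows that they have length zero, with the same rate.

\begin{corollary}\label{cor:dist}
Assume (A0), (A1) and (A2). For every $x_0\in K$ and $0<\delta\le1/2$, the $\delta$-neighbourhood of $\{|x-x_0|:x\in K\}$ has length at most $C/\log(1/\delta)$.
\end{corollary}

We give three families of examples. A hyperbolic rational map whose Julia set is a Cantor set in $\mathbb C$ yields a separated system satisfying (A0), by taking a fine Markov partition and the inverse branches of an iterate. Ji and Xie \cite[Theorem 1.1]{JX} proved that a rational map with an infinite linear conformal expanding repeller is of Latt\`es or monomial type. Those maps have connected Julia sets, so (A2) holds. For $z^2+c$ with $c>1/4$, the dimension of the Julia set is continuous in $c$, tends to zero as $c\to\infty$, and exceeds one for $c$ near $1/4$ \cite{DSZ}. So there are parameters satisfying (A1).

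The limit set of a Schottky group is described in the same way. If (A2) failed, then $g_j$ would linearise every composition along a loop at $j$. By uniqueness of the linearising coordinate, $g_j$ would be a M\"obius map sending all their repelling fixed points to infinity. This is impossible, since non-commuting elements of the group have no common fixed point.

Finally, take four maps $z\mapsto\lambda z+b$, with $b$ a corner of a square, and add $\epsilon z^2$ to one of them. Uniqueness of the linearising coordinate again gives (A2). For small $\epsilon\ne0$, some $\lambda$ near $1/4$ gives dimension one. Thus the theorems apply to arbitrarily small analytic perturbations of the four-corner Cantor set.

\begin{remark}
The four-corner set itself satisfies (A0) and (A1), so by \cite{BaV} assumption (A2) cannot be dropped. We use strong separation throughout, and we do not prove a lower bound in every direction.
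\end{remark}

Section \ref{sec:prelim} contains the distortion estimates, a spectral gap, and the rotation invariance of small-scale pictures. In Section \ref{sec:length} we count collinear triples, prove Theorem \ref{thm:all}, and then analyse the martingale.

\section{Preliminaries}\label{sec:prelim}
We assume (A0)--(A2) and rescale so that $\operatorname{diam}K=1$. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if this holds in both directions. Constants may depend on the system. From now on $d\theta$ is the uniform probability measure on $\mathbb R/2\pi\mathbb Z$. We fix a smooth even probability density $\varphi$, supported on $[-1,1]$ and positive on $(-1,1)$. For a function $\psi$ on $\mathbb R$ we put $\psi_r=r^{-1}\psi(\cdot/r)$.

\subsection{Cylinders and bounded distortion}
A \emph{word} $w=a_1\cdots a_m$ is a path in the graph, from $w^-$ to $w^+$. Vertices are words of length zero. Put $f_w=f_{a_1}\circ\cdots\circ f_{a_m}$, and call $K_w=f_w(K_{w^+})$ a \emph{cylinder}. We write $r_W$ for the diameter of a cylinder $W$, $r_w$ for that of $K_w$, and $\mu_W=\mu|_W/\mu(W)$. Let $T:K\to K$ be equal to $f_a^{-1}$ on $K_a$.

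The following facts are standard; see \cite{MU,PU}. On the convex hull of $K_{w^+}$ we have $|f_w'|\asymp r_w$, and $\cN_w=f_w''/f_w'$ and $\cN_w'$ are bounded uniformly in $w$. For $y,y'\in K_{w^+}$,
\begin{equation}\label{eq:dist}
|f_w(y)-f_w(y')|\asymp r_w|y-y'|,\qquad r_{wu}\asymp r_wr_u,\qquad \dist(K_w,K\setminus K_w)\gtrsim r_w,
\end{equation}
and $c^{|w|}\lesssim r_w\lesssim(r^*)^{|w|}$. For $x\in K$, $r\le1$ and Borel $E\subset K_{w^+}$,
\begin{equation}\label{eq:reg}
\mu(B(x,r))\asymp r,\qquad\mu(K_w)\asymp r_w,\qquad\mu(f_wE)=\int_E|f_w'|\,d\mu.
\end{equation}
There is a positive Lipschitz function $h_*$ on $K$ such that $\nu=h_*\mu$ is $T$-invariant and ergodic. The weights $p_u(y)=|f_u'(y)|h_*(f_uy)/h_*(y)$ satisfy $\sum_{|u|=N}p_u(y)=1$. Sums of this kind run over the words with $y\in K_{u^+}$.

For $0<s\le1$ let $\cQ(s)$ be the partition of $K$ into maximal cylinders of diameter at most $s$, and let $Q_s(x)$ be the member containing $x$. These partitions are nested. The members of $\cQ(s)$ have diameter and measure $\asymp s$, and mutual distances $\gtrsim s$. The set of $\theta$ with $|\pi_\theta z|\le\delta$ has measure $\asymp\min\{1,\delta/|z|\}$, so \eqref{eq:reg} gives
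\begin{equation}\label{eq:L2}
\iint Z_\delta^2\,dt\,d\theta\lesssim\log(2/\delta)\qquad(\delta\le1).
\end{equation}

\begin{lemma}\label{lem:flat}
There is $c>0$ such that for all $x\in K$, $r\le1$ and $\theta$, some $y\in K\cap B(x,r)$ has $|\pi_\theta(y-x)|\ge cr$.
\end{lemma}
\begin{proof}
Otherwise, rescaled copies of $K\cap B(x,r)$ converge to a compact subset $E$ of a line. The rescaled measures converge along a subsequence to a non-zero measure on $E$ which gives mass $O(t)$ to balls of radius $t$. Hence $E$ has positive length. But for each small $t$, the set $E$ inherits from $\cQ(tr)$ a decomposition into pieces of diameter at most $t$ and mutual distances $\gtrsim t$. So $E$ has no Lebesgue density point, a contradiction.
\end{proof}

\subsection{The order-two density}
Put $I(x;r',r)=\int_{r'<|y-x|\le r}|y-x|^{-1}d\mu(y)$.

\begin{lemma}\label{lem:density}
The limit \eqref{eq:D} exists almost everywhere and is a positive finite constant. Moreover,
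\[
\lim_{L\to\infty}\ \sup_{0<r\le1}\int\bigl|L^{-1}I(x;re^{-L},r)-2D\bigr|\,d\mu(x)=0.
\]
\end{lemma}
\begin{proof}
Integration by parts gives $I(x;e^{-L},1)=\int_0^Le^s\mu(B(x,e^{-s}))\,ds+O(1)$. Changing either radius by a bounded factor changes $I$ by $O(1)$. Also $|f_w'(y)|/|f_w(y)-f_w(x)|=|y-x|^{-1}+O(1)$ on $K_{w^+}$. Therefore
\begin{equation}\label{eq:cocycle}
I(f_wx;r_we^{-L},r_w)=I(x;e^{-L},1)+O(1).
\end{equation}
Let $\ell_m(x)$ be the diameter of the cylinder of length $m$ containing $x$. Both $I(x;\ell_m(x),1)$ and $\log\ell_m(x)$ are additive over $T$ up to $O(1)$. Kingman's theorem shows that $L^{-1}I(x;e^{-L},1)$ converges almost everywhere to a constant, which is positive and finite by \eqref{eq:reg}. For the last assertion, apply \eqref{eq:cocycle} on each member of $\cQ(r)$ and use bounded convergence.
\end{proof}

\subsection{The compact group extension}
The rotation skew product is assumed to be ergodic in \cite{BJ}. We need exponential mixing, jointly with the contraction. Results of this type go back to Dolgopyat \cite{Dol}, and planar versions are in \cite{OW,ARW1}. We include a proof, based on the same cancellation mechanism, of the form that we use.

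For $\zeta=b+\ii k$, with $b\in\mathbb R$ and $k\in\mathbb Z\setminus\{0\}$, put
\[
\chi_u=\exp\bigl(\ii b\log|f_u'|+\ii k\arg f_u'\bigr),\qquad
\mathcal L_\zeta^Ng=\sum_{|u|=N}p_u\,\chi_u\cdot g\circ f_u.
\]
Let $\|\cdot\|$ be the norm of $L^2(\nu)$, and let
\[
[g]^2=\sum_j\iint_{K_j\times K_j}\frac{|g(y)-g(y')|^2}{|y-y'|^2}\,d\nu(y)\,d\nu(y').
\]
By \eqref{eq:reg},
\begin{equation}\label{eq:min}
\int\frac{\min\{1,|\zeta||y-y'|\}^2}{|y-y'|^2}\,d\nu(y')\lesssim|\zeta|.
\end{equation}

\begin{proposition}\label{prop:gap}
There is $c>0$ such that $\|\mathcal L_\zeta^Ng\|^2\lesssim e^{-cN}(\|g\|^2+[g]^2/|\zeta|)$, uniformly in $\zeta$, $N$ and $g$.
\end{proposition}
\begin{proof}
\emph{Step 1.} We have $\cN_{uw}=(\cN_u\circ f_w)f_w'+\cN_w$. Hence for a left-infinite path $\omega$ ending at $j$, the functions $\cN_w$ of its suffixes converge exponentially fast, locally uniformly on $U_j$, to a holomorphic function $\cN_\omega$. Suppose that $\cN_\omega(y)$ is independent of $\omega$ for some $y\in K$. By the same identity this holds at all points $f_w(y)$, which are dense in $K$. Thus $\cN_\omega$ depends only on the last vertex $j$. The solutions of $g_j''/g_j'=\cN_\omega$ then contradict (A2).

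By compactness there are therefore $c_1,N_0$ such that, for $y\in K$ and $N\ge N_0$, the pairs of words $u,v$ of length $N$ with $|\cN_u(y)-\cN_v(y)|\ge c_1$ have total weight $\sum p_u(y)p_v(y)\gtrsim1$. For such a pair, the argument of $\chi_u(y')\overline{\chi_u(y)}\,\overline{\chi_v(y')}\chi_v(y)$ is
\[
\re\bigl(\bar\zeta\,(\cN_u(y)-\cN_v(y))(y'-y)\bigr)+O(|\zeta||y'-y|^2).
\]
Fix a small $\sigma>0$. By Lemma \ref{lem:flat}, this argument has absolute value $\asymp\sigma$ on a ball of radius $\asymp\sigma/|\zeta|$ which is centred in $K$ and contained in $B_y=B(y,\sigma/|\zeta|)$. Hence
\begin{equation}\label{eq:uni}
|\zeta|\int_{B_y}\sum_{u,v}p_u(y)p_v(y)\bigl|\chi_u(y')\overline{\chi_u(y)}-\chi_v(y')\overline{\chi_v(y)}\bigr|^2d\nu(y')\gtrsim1.
\end{equation}

\emph{Step 2.} Put $G=\mathcal L_\zeta^Ng$. The constants in this step do not depend on $N\ge N_0$. Changing variables with \eqref{eq:dist} and \eqref{eq:reg} gives
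\begin{equation}\label{eq:change}
\sum_{|u|=N}\iint_{K_{u^+}\times K_{u^+}}p_u(y)\frac{|g(f_uy)-g(f_uy')|^2}{|y-y'|^2}\,d\nu\,d\nu\lesssim(r^*)^N[g]^2.
\end{equation}
Since $|p_u\chi_u(y)-p_u\chi_u(y')|\lesssim p_u(y)\min\{1,|\zeta||y-y'|\}$, the Cauchy--Schwarz inequality, \eqref{eq:min} and \eqref{eq:change} yield
\begin{equation}\label{eq:LY}
[G]^2\lesssim|\zeta|\,\|g\|^2+(r^*)^N[g]^2.
\end{equation}
Next, $\int\sum_up_u|G-\chi_u\,g\circ f_u|^2d\nu=\|g\|^2-\|G\|^2$. Put $\Delta_u=G(y)\overline{\chi_u(y)}-G(y')\overline{\chi_u(y')}$ and compare its two terms with $g(f_uy)$ and $g(f_uy')$. Using \eqref{eq:change} we get
\[
|\zeta|\iint_{y'\in B_y}\sum_up_u(y)|\Delta_u|^2\,d\nu\,d\nu\lesssim\|g\|^2-\|G\|^2+(r^*)^N[g]^2/|\zeta|.
\]
On the other hand,
\[
\chi_u(y')\Delta_u-\chi_v(y')\Delta_v=G(y)\bigl(\chi_u(y')\overline{\chi_u(y)}-\chi_v(y')\overline{\chi_v(y)}\bigr),
\]
so by \eqref{eq:uni} the left side of the preceding inequality is $\gtrsim\|G\|^2$. Consequently
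\begin{equation}\label{eq:coercive}
\|G\|^2\le(1-c)\|g\|^2+(r^*)^N[g]^2/|\zeta|.
\end{equation}

\emph{Step 3.} Choose $\epsilon$ small and then $N$ large. By \eqref{eq:LY} and \eqref{eq:coercive}, the operator $\mathcal L_\zeta^N$ multiplies $\|g\|^2+\epsilon[g]^2/|\zeta|$ by at most $1-c/2$. Iterate, and use $\|\mathcal L_\zeta g\|\le\|g\|$ for the remaining steps.
\end{proof}

\subsection{Rotation invariance of small-scale pictures}
The next proposition says that a prescribed direction at $x$ may be replaced by a uniformly random one. It is the only consequence of (A2) used later.

\begin{proposition}\label{prop:iso}
There is $c_0\in(0,1]$ with the following property. Let $W$ be a cylinder, $s>0$, and let $\alpha:W\to\mathbb R/2\pi\mathbb Z$ have Lipschitz constant $O(1/r_W)$. Let $g:\mathbb C\to\mathbb R$ be Lipschitz and supported in the unit disc, and let $G:\mathbb R\to\mathbb R$ be $1$-Lipschitz. Put
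\[
Y(x,\theta)=\frac1s\int g\Bigl(e^{-\ii\theta}\,\frac{x'-x}{s}\Bigr)d\mu(x').
\]
Then
\[
\int G(Y(x,\alpha(x)))\,d\mu_W(x)=\iint G(Y(x,\theta))\,d\theta\,d\mu_W(x)+O\bigl(\Lip(g)\,(s/r_W)^{c_0}\bigr).
\]
\end{proposition}
\begin{proof}
Normalise so that $\Lip(g)=1$ and $G(0)=0$. Then $Y$ is bounded, so we may assume that $\sigma=s/r_W$ is small. Let $W=K_w$, and choose $N\asymp\log(1/\sigma)$ so that $r_u\ge\sigma^{1/2}$ whenever $|u|=N$. Let $x$ have law $\mu_W$. Write $x=f(y)$ with $f=f_{wu}$ and $|u|=N$, and put $\tau=\log|f'(y)|$.

By \eqref{eq:dist}, every point of $K\cap B(x,s)$ is $f(y')$ with $|y'-y|\lesssim\sigma^{1/2}$. Linearising $f$ at $y$ gives, for every $\theta$,
\[
Y(x,\theta)=Y^*(y,\tau,\arg f'(y)-\theta)+O(\sigma^{1/2}),
\]
where
\[
Y^*(y,\tau,\omega)=\frac{e^\tau}{s}\int g\Bigl(e^{\tau+\ii\omega}\,\frac{y'-y}{s}\Bigr)d\mu(y').
\]
The function $\Psi=G(Y^*)-\int G(Y^*)\,d\omega$ is bounded and Lipschitz in $(\tau,\omega)$, uniformly in $y$. It suffices to prove $\E\Psi(y,\tau,\vartheta)=O(e^{-cN})$, where $\vartheta=\arg f'(y)-\alpha(x)$.

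For bounded Borel $\phi$ and $\zeta=b+\ii k$ with $k\ne0$,
\[
\E\bigl[\phi(y)e^{\ii(b\tau+k\vartheta)}\bigr]=\int\phi\,\mathcal L_\zeta^Ng_\zeta\,d\nu,\qquad
g_\zeta=\mathbf 1_{K_{w^+}}\frac{|f_w'|\,\chi_w\,e^{-\ii k\,\alpha\circ f_w}}{h_*\,\mu(W)}.
\]
The function $g_\zeta$ is bounded and has Lipschitz constant $O(|\zeta|)$, so $[g_\zeta]^2\lesssim|\zeta|$ by \eqref{eq:min}. By Proposition \ref{prop:gap}, the expectation is $O(\|\phi\|_\infty e^{-cN})$.

The variable $\tau$ lies in an interval of length $O(N)$. Multiply $\Psi$ by a Lipschitz cut-off equal to one on this interval. Then convolve it in $(\tau,\omega)$ with a kernel of integral one which has spectrum in $|b|,|k|\le M$ and first absolute moment $O(1/M)$. This changes its relevant values by $O(1/M)$. The result is a superposition of functions $\phi_{b,k}(y)e^{\ii(b\tau+k\omega)}$ with $k\ne0$ and $|\phi_{b,k}|\lesssim N$. So $|\E\Psi|\lesssim M^{-1}+NM^2e^{-cN}$. Take $M=e^{cN/4}$.
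\end{proof}

\subsection{Fourier decay and energy}
Polynomial Fourier decay is known for related measures \cite{ARW1,BKS}. We need it uniformly over cylinders.

\begin{lemma}\label{lem:fourier}
There is $\gamma\in(0,1)$ such that $|\widehat{\mu_W}(\xi)|\lesssim(1+r_W|\xi|)^{-\gamma}$ for all cylinders $W$.
\end{lemma}
\begin{proof}
We may assume that $R=(r_W|\xi|)^{c_0/4}$ is large. Put $s=R/|\xi|$. Let $\chi$ be a smooth radial probability density supported in $B(0,1/2)$. The convolution of $e^{-\ii\xi\cdot x}d\mu_W(x)$ with $s^{-2}\chi(\cdot/s)$ has integral $\widehat{\mu_W}(\xi)$, and its support has area $O(sr_W)$. The Cauchy--Schwarz inequality gives
\[
|\widehat{\mu_W}(\xi)|^2\lesssim\int Y(x,0)\,d\mu_W(x),\qquad\text{with }g(z)=(\chi*\chi)(z)\cos(s\xi\cdot z).
\]
Here $\Lip(g)\lesssim R$, and the average of $g$ over the circle through $z$ is $O((R|z|)^{-1/2})$. By Proposition \ref{prop:iso} and \eqref{eq:reg}, the integral is $O(R^{-1/2})$.
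\end{proof}

For a cylinder $Q$, let $m_{Q,\theta}$ be the law of $\pi_\theta(y)/r_Q$ under $\mu_Q$. For $R\ge1$ put
\[
\cE_R(Q,\theta)=R\,(m_{Q,\theta}\times m_{Q,\theta})\{|t-t'|\le1/R\}.
\]
Comparison with a grid of intervals shows that $\cE_{R'}\lesssim\cE_R$ for $R'\le2R$, and that
\begin{equation}\label{eq:planch}
\int\frac{|\widehat{m_{Q,\theta}}(\xi)|^2}{1+\xi^2/R^2}\,d\xi=\pi R\iint e^{-R|t-t'|}\,dm_{Q,\theta}\,dm_{Q,\theta}\lesssim\cE_R(Q,\theta).
\end{equation}
For $x\ne y$, let $\theta_{xy}$ be an angle with $\pi_{\theta_{xy}}(x-y)=0$. It is defined modulo $\pi$. Put $\eta=c_0/4$.

\begin{lemma}\label{lem:energy}
For $x\in K$, $0<s\le d\le1$ and $1\le R\le(d/s)^\eta$,
\[
\int_{d/2<|y-x|\le d}\cE_R(Q_s(y),\theta_{xy})\,d\mu(y)\lesssim d\log(2R).
\]
\end{lemma}
\begin{proof}
Since $\cE_R\le R$, we may assume $s\le d/4$. Cover the annulus by $O(1)$ cylinders $W\in\cQ(d/4)$. On each of them $\alpha(y)=\arg(y-x)+\pi/2$ has Lipschitz constant $O(1/d)$. It varies by $O(s/d)=O(1/R)$ on $Q_s(y)$. So the integral over $W$ is at most a constant times
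\[
\frac Rs\int_W\mu\{y'\in B(y,s):|\pi_{\alpha(y)}(y'-y)|\le Cs/R\}\,d\mu(y).
\]
Apply Proposition \ref{prop:iso} at radius $2s$, with $g$ a majorant of $R$ times the indicator of the corresponding strip. We can arrange that $\Lip(g)\lesssim R^2$ and that its circular averages are $O(\min\{R,1/|z|\})$. The result is $O\bigl(d\log(2R)+dR^2(s/d)^{c_0}\bigr)$.
\end{proof}

\section{Length of projections}\label{sec:length}
We first prove that the multiplicity along a line through a typical point is uniformly integrable at its natural size. This gives Theorem \ref{thm:all}. Both facts are then used to control the jumps of the martingale.

\subsection{Collinear triples}
Define $\epsilon>0$ by $\epsilon(1+1/\eta)=\gamma\eta/2$, and let $B\ge2$. Suppose $d/2<|x-y|\le d$, where $d$ is a power of two. The ordered pair $(x,y)$ is \emph{$B$-good} if
\[
\cE_{2^{\eta k}}(Q_{2^{-k}d}(y),\theta_{xy})\le B2^{\epsilon k}\qquad\text{for all integers }k\ge0.
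\]
Lemma \ref{lem:energy} and Markov's inequality give, for every $x$ and $d$,
\begin{equation}\label{eq:bad}
\mu\{y:d/2<|y-x|\le d,\ (x,y)\text{ is not $B$-good}\}\lesssim d/B.
\end{equation}
The next proof combines the Fourier decay of one factor of a convolution with energy bounds for the others, in the spirit of \cite{Shm}.

\begin{lemma}\label{lem:triple}
Let $W$ be a cylinder, let $d_1\le d_2\le2r_W$ be powers of two, and let $t>0$. Let $\mathcal T$ be the set of $(x,y,z)\in W^3$ such that $(x,y)$ and $(x,z)$ are $B$-good, the shortest side of the triangle has length in $(d_1/2,d_1]$, the longest has length in $(d_2/2,d_2]$, and $|\det(y-x,z-x)|\le td_1d_2$. Then
\[
\mu^3(\mathcal T)\lesssim B^C\,t\,d_1d_2\,\mu(W).
\]
\end{lemma}
\begin{proof}
Split $\mathcal T$ into three parts and treat each separately. We may then label the vertices $x_1,x_2,x_3$ so that $x_1x_2$ is a shortest side and $x=x_p$ for a fixed index $p$. Let $\mathcal S\subset W^3$ be defined by $d_1/4\le|x_1-x_2|\le2d_1$ and $d_2/8\le|x_3-x_i|\le2d_2$ for $i=1,2$. Put
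\[
F=\frac{\det(x_2-x_1,x_3-x_1)}{d_1d_2},\qquad m=\frac{\mu^3}{d_1d_2\,\mu(W)}.
\]
Then $m(\mathcal S)\lesssim1$.

\emph{Coarse scales.} We claim that
\begin{equation}\label{eq:base}
m(\mathcal S\cap\{|F|\le u\})\lesssim u\qquad\text{for }u\ge(d_1/d_2)^{c_0/2}.
\end{equation}
Assume $u\le1$ and fix $x_3$. The point $x_1$ lies in one of $O(1)$ members of $\cQ(d_2/16)$, on which $\alpha(x_1)=\arg(x_3-x_1)$ has Lipschitz constant $O(1/d_2)$. The point $x_2$ lies in the part of an annulus about $x_1$ that makes an angle $O(u)$ with this direction or its opposite. Proposition \ref{prop:iso}, with $s=4d_1$ and $\Lip(g)\lesssim1/u$, bounds the measure of such pairs by $O\bigl(d_1d_2(u+u^{-1}(d_1/d_2)^{c_0})\bigr)$. This proves \eqref{eq:base}.

\emph{Finer scales.} For $k\ge4$, a \emph{$k$-box} is a product $Q_1\times Q_2\times Q_3$ with $Q_1,Q_2\in\cQ(2^{-k}d_1)$ and $Q_3\in\cQ(2^{-k}d_2)$. Let $G_k\subset\mathcal S$ be the union of the $k$-boxes that meet $\mathcal T$. These sets decrease with $k$. Put
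\[
t_k=2^{-(1+\eta)k},\qquad S_k=\int_{G_k}\varphi_{t_k}(F)\,dm.
\]
We may assume that $t$ is small. Let $k_1$ be the largest integer with $t_{k_1}\ge2t$. Since $m(\mathcal T)\lesssim tS_{k_1}$, it suffices to show $S_{k_1}\lesssim B^C$. Put $k_*=\lceil\eta\log_2(d_2/d_1)+C_1\log_2B\rceil$, with $C_1$ a large constant. By \eqref{eq:base}, $S_k\lesssim B^{2C_1}$ for $k\le k_*$.

Let $k_*\le k<k_1$ and $R=2^{\eta k}$. Take a $k$-box containing a point $(x_1^0,x_2^0,x_3^0)\in\mathcal T$. For $i\ne p$ put $\theta_i=\theta_{x_p^0x_i^0}$, and let $\theta_p$ be either of these angles. Since $|F(x^0)|\le2^{-k}$, the three sides are parallel up to an angle $O(2^{-k})$. The gradient of $F$ in $x_i$ is perpendicular to the opposite side. Its length is $\asymp1/d_1$ for $i=1,2$ and $\asymp1/d_2$ for $i=3$. So on the box
\begin{equation}\label{eq:lin}
F=F(x^0)+2^{-k}\sum_{i=1}^3\lambda_i\frac{\pi_{\theta_i}(x_i-x_i^0)}{r_{Q_i}}+O(2^{-2k}),\qquad|\lambda_i|\asymp1.
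\end{equation}
For $i\ne p$, the cylinder $Q_i$ occurs in the definition of goodness with an index between $k-1$ and $k+\log_2(d_2/d_1)\le k(1+1/\eta)$. Hence $\cE_R(Q_i,\theta_i)\lesssim BR^{\gamma/2}$.

Write $\varphi_{t_{k+1}}-\varphi_{t_k}=\psi_{t_k}$, where $\psi$ is a fixed smooth function of compact support and integral zero. By \eqref{eq:lin} and Fourier inversion, the average of $\psi_{t_k}(F)$ over the box has absolute value at most a constant times
\[
2^k\int|\widehat\psi(\xi/R)|\prod_{i=1}^3|\widehat{m_{Q_i,\theta_i}}(\lambda_i\xi)|\,d\xi+t_k^{-2}2^{-2k}.
\]
Lemma \ref{lem:fourier} gives $|\widehat\psi(\xi/R)\,\widehat{m_{Q_p,\theta_p}}(\lambda_p\xi)|\lesssim R^{-\gamma}(1+\xi^2/R^2)^{-1}$. Apply the Cauchy--Schwarz inequality and \eqref{eq:planch} to the other two factors. The average is then $O(2^kBR^{-\gamma/2})$. Since $\varphi\ge0$ and $G_{k+1}\subset G_k$,
\[
S_{k+1}\le S_k+CBR^{-\gamma/2}\,2^km(G_k).
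\]
On $G_k$ we have $|F|\lesssim2^{-k}$. So $2^km(G_k)\lesssim S_{k'}$ for some $k'=k/(1+\eta)-O(1)$, and $4\le k'\le k$ if $C_1$ is large. Therefore
\[
\max_{i\le k+1}S_i\le(1+CB2^{-\eta\gamma k/2})\max_{i\le k}S_i.
\]
The product of these factors over $k\ge k_*$ is bounded if $C_1\ge2/(\eta\gamma)$.
\end{proof}

\begin{proposition}\label{prop:ui}
Let $W$ be a cylinder, $\ell\ge1$ and $\delta=r_We^{-\ell}$. On the probability space $(\mu_W\times d\theta)$ put
\[
\Xi(x,\theta)=\delta^{-1}\mu\{y\in W:|\pi_\theta(y-x)|\le\delta\}.
\]
There is $c>0$ such that $\E\,\Xi\asymp\ell$, $\ \mathbb P(\Xi\ge c\ell)\ge c$, and
\begin{equation}\label{eq:ui}
\E[\Xi;\ \Xi\ge A\ell]\lesssim A^{-c}\ell\qquad(A\ge1).
\end{equation}
\end{proposition}
\begin{proof}
Integrating first in $\theta$ gives $\E\,\Xi\asymp\iint_{y\in W}\min\{\delta^{-1},|x-y|^{-1}\}\,d\mu(y)\,d\mu_W(x)\asymp\ell$. Write $\Xi=\Xi_0+\Xi_1+\Xi_2$, where $\Xi_0=O(1)$ counts the $y$ with $|y-x|\le\delta$, $\Xi_1$ counts the other $y$ for which $(x,y)$ is $B$-good, and $\Xi_2$ counts the rest. By \eqref{eq:bad}, $\E\,\Xi_2\lesssim\ell/B$.

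Expand $\E\,\Xi_1^2$ as an integral over triples $(x,y,z)$. Those with $|y-z|\le\delta$ contribute $O(\ell)$. The others fall into $O(\ell^2)$ classes $(d_1,d_2)$ as in Lemma \ref{lem:triple}. For such a triple, the set of admissible $\theta$ has measure $O(\delta/d_2)$, and it is empty unless $|\det(y-x,z-x)|\le2\delta d_2$. Lemma \ref{lem:triple} with $t=2\delta/d_1$ shows that each class contributes $O(B^C)$. Thus $\E(\Xi_0+\Xi_1)^2\lesssim B^C\ell^2$, and
\[
\E[\Xi;\ \Xi\ge A\ell]\lesssim\ell/B+B^C\ell/A.
\]
Taking $B=2+A^{1/(C+1)}$ proves \eqref{eq:ui}. The lower bound for the probability follows from \eqref{eq:ui} and $\E\,\Xi\gtrsim\ell$.
\end{proof}

\subsection{The projection upper bound}
We use the covering of high multiplicities that appears in \cite{NPV}, together with an induction on scales that avoids any loss.

\begin{theorem}\label{thm:upper}
Let $W_0$ be a cylinder. Let $h$ be $C^2$ near its convex hull, with $|\nabla h|\asymp1$ and $\|D^2h\|\lesssim1/r_{W_0}$ on that hull. Then for all cylinders $W\subset W_0$ and $0<\delta\le r_W$,
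\[
|h(W)(\delta)|\lesssim\frac{r_W}{\log(2r_W/\delta)}.
\]
\end{theorem}
\begin{proof}
Let $V\subset W_0$ be a cylinder and $\rho$ a large number. Put $s=r_V\rho^{-3/c_0}$ and $\delta=s/\rho=r_V/P$, where $P=\rho^{1+3/c_0}$. At radius $2s$ choose $g$, with $\Lip(g)\lesssim\rho^2$, so that $Y(x,\theta)$ lies between
\[
\delta^{-1}\mu\{y\in B(x,s):|\pi_\theta(y-x)|\le\delta\}\quad\text{and}\quad
\delta^{-1}\mu\{y\in B(x,2s):|\pi_\theta(y-x)|\le2\delta\}.
\]
Proposition \ref{prop:ui}, applied to the members of $\cQ(s)$ inside $V$, shows that $Y\ge c\log\rho$ with $(\mu_V\times d\theta)$-probability at least $c$. Apply Proposition \ref{prop:iso} with $\alpha=\arg\nabla h$ and with $G$ a Lipschitz version of this threshold. The error is $O(1/\rho)$. Taylor's formula, with $s^2/r_{W_0}\le\delta$, then gives
\begin{equation}\label{eq:crowd}
\mu\{y\in V:|h(y)-h(x)|\le Cr_V/P\}\gtrsim(r_V/P)\log P
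\end{equation}
for all $x$ in a set of $\mu_V$-measure at least some $c_2>0$. This holds for every large $P$.

For $R\ge1$ let $A(R)=\sup_{W\subset W_0}r_W^{-1}|h(W)(r_W/R)|$. This function is bounded and non-increasing. Fix an integer $J$, let $R$ be large, and put $P=R^{1/(3J)}$ and $\delta_j=r_WP^{-j}$. For $1\le j\le J$, call $Q\in\cQ(\delta_j)$, $Q\subset W$, \emph{crowded} if $h(Q)$ lies in an interval $I$ with
\[
|I|\ge\delta_j,\qquad\mu(W\cap h^{-1}I)\ge c_3|I|\log P.
\]
If $c_3$ is small, \eqref{eq:crowd} shows that at each of the $J$ steps, crowded cylinders cover a proportion at least $c_2$ of each cylinder of the previous step. So the members of $\cQ(\delta_J)$ in $W$ that lie in no crowded cylinder have total measure at most $(1-c_2)^J\mu(W)$. Each such $Q$ has $r_Q\asymp r_WR^{-1/3}$, and hence $|h(Q)(r_W/R)|\le r_QA(R^{1/2})$.

The $r_W/R$-neighbourhoods of the images of the crowded cylinders lie in the union of the intervals $3I$. By the Vitali covering lemma, this union has length $O(r_W/\log P)$. We obtain
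\[
A(R)\le\frac{CJ}{\log R}+C(1-c_2)^JA(R^{1/2}),
\]
with $C$ independent of $J$. Fix $J$ so that $C(1-c_2)^J\le1/4$. Then
\[
A(R)\log R\le CJ+\tfrac12A(R^{1/2})\log R^{1/2}
\]
for all large $R$. Hence $A(R)\log R$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all} and Corollary \ref{cor:dist}]
For the theorem, split $K$ into finitely many small cylinders and apply Theorem \ref{thm:upper}. For the corollary, cover each dyadic annulus $d/2<|x-x_0|\le d$, with $d\ge\delta^{1/2}$, by $O(1)$ members of $\cQ(d/4)$. On these, $h(x)=|x-x_0|$ satisfies the hypotheses of Theorem \ref{thm:upper} uniformly. The annulus contributes $O(d/\log(1/\delta))$, and the remaining ball contributes $O(\delta^{1/2})$.
\end{proof}

\subsection{The zoom-in martingale}
For the rest of the paper $\delta=e^{-n}$ is small, and
\[
N=\lfloor n/(\log n)^2\rfloor,\qquad L=n/N,\qquad\rho=e^L,\qquad r_k=\rho^{-k}\quad(0\le k\le N).
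\]
Thus $r_N=\delta$, and any positive power of $\rho$ grows faster than every power of $n$. Put $\Phi_N=\varphi_\delta$ and $\Phi_k=\varphi_{r_k}*\Phi_{k+1}$. The density $\Phi_k$ is even and supported in $[-2r_k,2r_k]$. For a Borel set $E\subset K$ let
\[
F_k^E(\theta,t)=\int_E\Phi_k(t-\pi_\theta x)\,d\mu(x).
\]
Let $t_0$ be distributed according to Lebesgue measure, let $U_0,\dots,U_{N-1}$ be independent with density $\varphi$, and put $t_{k+1}=t_k+r_kU_k$. We write $\E_\theta$ for integration over $t_0$ and the $U_k$ with $\theta$ fixed, and $\E=\int\E_\theta\,d\theta$. Each $t_k$ is again distributed according to Lebesgue measure, and
\[
M_k^E=F_k^E(\theta,t_k)
\]
is a non-negative martingale with $\E_\theta M_k^E=\mu(E)$. Its increment $X_k^E=M_{k+1}^E-M_k^E$ is the value at $(\theta,t_k,U_k)$ of the function
\[
X_k^E(\theta,t,u)=\int_E\psi(t-\pi_\theta x)\,d\mu(x),\qquad\psi=\Phi_{k+1}(\cdot+r_ku)-\Phi_k.
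\]
We omit the superscript when $E=K$.

Fix $k$ and $u\in[-1,1]$, and put $\kappa(t)=\int\psi(t+t')\psi(t')\,dt'$. This function is even, has integral zero, and is supported in $[-4r_k,4r_k]$. It satisfies
\begin{equation}\label{eq:kappa}
\|\kappa\|_1\le4,\qquad|\kappa'|\lesssim r_{k+1}^{-2},\qquad|\widehat\kappa(\xi)|\lesssim\min\{r_k|\xi|,\,1,\,(r_{k+1}|\xi|)^{-1}\}.
\end{equation}
Its angular average is
\[
\bar\kappa(z)=\int\kappa(\pi_\theta z)\,d\theta=\frac1\pi\int_{-|z|}^{|z|}\frac{\kappa(t)\,dt}{\sqrt{|z|^2-t^2}}.
\]
For $|z|\ge8r_k$ we have $\bar\kappa(z)=O(r_k^2/|z|^3)$. Since $\kappa=\Phi_{k+1}*\Phi_{k+1}+O(1/r_k)$, we also have $\bar\kappa=O(1/r_{k+1})$ everywhere, and
\[
\bar\kappa(z)=\frac1{\pi|z|}+O\Bigl(\frac{r_{k+1}^2}{|z|^3}+\frac1{r_k}\Bigr)\qquad(8r_{k+1}\le|z|\le8r_k).
\]
Put $e_k(x)=\pi^{-1}I(x;r_{k+1},r_k)$, so that $0\le e_k\lesssim L$. If $\chi$ takes values in $[0,1]$ and equals one on $B(0,8r_k)$, these estimates give
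\begin{equation}\label{eq:ek}
\int(\chi\bar\kappa)(y-x)\,d\mu(y)=e_k(x)+O(1).
\end{equation}
They also give, for every $u$,
\begin{equation}\label{eq:var}
\iint X_k^E(\theta,t,u)^2\,dt\,d\theta=\iint_{E\times E}\bar\kappa(y-x)\,d\mu\,d\mu\lesssim L\mu(E).
\end{equation}
Finally, put $v=2D/\pi$. By Lemma \ref{lem:density}, uniformly in $k$,
\begin{equation}\label{eq:cesaro}
\int|e_k-vL|\,d\mu=o(L).
\end{equation}

\subsection{Conditional variances}
In the next statement no regularity in $\theta$ is required of the weight.

\begin{proposition}\label{prop:var}
There is an integer $p$ with the following property. Let $p\le k<N$ and $|u|\le1$. Let $H(\theta,t)$ be Borel, with $|H|\le1$ and Lipschitz constant $O(1/r_{k-p})$ in $t$. Then
\[
\iint H(\theta,t)X_k(\theta,t,u)^2\,dt\,d\theta=\iint H(\theta,\pi_\theta x)\,e_k(x)\,d\mu(x)\,d\theta+O(1).
\]
\end{proposition}
\begin{proof}
Expand the square. By \eqref{eq:L2}, the resulting integral is still $O(n)$ if $\psi$ is replaced by $|\psi|$. So any change of size $O(1/\rho)$ in the weight costs only $O(n/\rho)$. In particular, the left side is
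\[
\iiint H(\theta,\pi_\theta x)\,\kappa(\pi_\theta(y-x))\,d\mu(y)\,d\mu(x)\,d\theta+O(1).
\]
Put $r=r_{k+1}$, $s=\rho^2r$ and $\Delta=\rho^{p_1}r$, where $p_1=\lceil3+2/\eta\rceil\ge11$. Let $\chi$ be a radial cut-off with values in $[0,1]$ and Lipschitz constant $O(1/\Delta)$, equal to one on $B(0,\Delta/2)$ and supported in $B(0,\Delta)$. Split the integral using $\chi(y-x)$ and $1-\chi(y-x)$.

\emph{Near pairs.} On each $W\in\cQ(\rho^pr)$ the weight $H(\theta,\pi_\theta x)$ varies by $O(1/\rho)$, so we may freeze it. For fixed $\theta$, apply Proposition \ref{prop:iso} to $W$ at radius $\Delta$, with $\alpha\equiv\theta$, $G$ the identity, and $g(z)=\Delta\chi(\Delta z)\kappa(\Delta\re z)$. The error is $O(\rho^{2p_1+c_0(p_1-p)})$, which is $O(1)$ for large $p$. By \eqref{eq:ek}, the near pairs give the asserted main term up to $O(1)$.

\emph{Far pairs.} Freeze $H(\theta,\pi_\theta x)(1-\chi(y-x))$ on each product $Q\times Q'$ with $Q,Q'\in\cQ(s)$. It remains to bound the sum of
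\[
\Sigma(Q,Q')=\int\Bigl|\iint_{Q\times Q'}\kappa(\pi_\theta(y-x))\,d\mu\,d\mu\Bigr|\,d\theta
\]
over the pairs at distance at least $\Delta/4$. Choose any $x_0\in Q$ and $y_0\in Q'$, and put $d=|x_0-y_0|$ and $\theta_0=\theta_{x_0y_0}$. Only angles within $O(s/d)$ of $\theta_0$ or $\theta_0+\pi$ contribute, and the two ranges contribute equally. On the first,
\[
\pi_\theta(y-x)=t+\pi_{\theta_0}(y-y_0)-\pi_{\theta_0}(x-x_0)+O(s^2/d),\qquad t=\pi_\theta(y_0-x_0),
\]
with $|t|\lesssim s$ and $d\theta\asymp dt/d$. The Cauchy--Schwarz inequality and Plancherel's theorem give
\[
\frac{d\,\Sigma(Q,Q')}{\mu(Q)\mu(Q')}\lesssim\Bigl(s\int|\widehat\kappa(\xi)|^2|\widehat{m_{Q,\theta_0}}(r_Q\xi)|^2|\widehat{m_{Q',\theta_0}}(r_{Q'}\xi)|^2d\xi\Bigr)^{1/2}+\frac{s^3}{dr^2}.
\]
By \eqref{eq:kappa} and Lemma \ref{lem:fourier}, the product of the first two factors in the integrand is $O(\rho^{-2\gamma}(1+r^2\xi^2)^{-1})$. By \eqref{eq:planch}, the right side is therefore $O\bigl(\rho^{-\gamma}(1+\cE_{\rho^2}(Q',\theta_0))\bigr)$. Average over the choice of $x_0,y_0$ and sum over the pairs. The total is at most a constant times
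\[
\rho^{-\gamma}\iint_{|x-y|\ge\Delta/4}\frac{1+\cE_{\rho^2}(Q_s(y),\theta_{xy})}{|x-y|}\,d\mu(y)\,d\mu(x).
\]
The choice of $p_1$ allows us to apply Lemma \ref{lem:energy} in each of the $O(n)$ dyadic annuli. The far pairs thus contribute $O(\rho^{-\gamma}nL)=O(1)$.
\end{proof}

\subsection{Large increments}
Proposition \ref{prop:var} leaves open the possibility that the variance is carried by rare jumps of order $n$. We now exclude it. Put $\beta=1/30$ and $\Theta=n^{1-\beta}$.

\begin{proposition}\label{prop:jump}
We have $\sum_{k<N}\E[X_k^2;\ |X_k|>2\Theta]\lesssim N$.
\end{proposition}
\begin{proof}
Put $\ell=n^{1-2\beta}$, $m=\lceil\ell/L\rceil$ and $q=2p+3$. Divide the steps into epochs $im\le k<(i+1)m$. By \eqref{eq:var}, the epoch $i=0$ contributes $O(\ell)=O(N)$. For $i\ge1$ put
\[
\mathcal W=\cQ(r_{(i-1)m}),\qquad s=r_{(i-1)m+q},\qquad\mathcal V=\cQ(s).
\]
For $V,V'\in\mathcal V$ write $V\nsim V'$ if they lie in different members of $\mathcal W$. In that case $\dist(V,V')\gtrsim\rho^qs$.

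Fix $k$ in the epoch, drop it from the notation $X_k^E$, and put $r'=r_{k-p}$. Note that $\log(s/r')\asymp\ell$. For $R>0$ define
\[
b_R(\theta,t)=\#\{V\in\mathcal V:\dist(t,\pi_\theta V)\le R\},\qquad
c_R(\theta,t,u)=\frac1R\sum_{V\in\mathcal V}\int_{t-R}^{t+R}X^V(\theta,t',u)^2\,dt'.
\]
Take $R=Ar'$, where $A$ is a large constant determined in Step 2. Let $\mathcal G$ be the set of $(\theta,t,u)$ where
\[
Z_R\le n^{1+\beta},\qquad b_R\le n^{4\beta},\qquad c_R\le n^{1+4\beta}.
\]
We also regard $\mathcal G$ as the event that $(\theta,t_k,U_k)\in\mathcal G$.

\emph{Step 1: the complement of $\mathcal G$.} Fix $u$. By \eqref{eq:L2}, Theorem \ref{thm:upper} and \eqref{eq:var} respectively,
\[
\iint Z_{3R}^2\,dt\,d\theta\lesssim n,\qquad\iint b_{3R}\,dt\,d\theta\lesssim1/\ell,\qquad\iint c_{3R}\,dt\,d\theta\lesssim L.
\]
Let $S$ be the set of $(\theta,t)$ within distance $2R$, in the variable $t$, of the complement of $\mathcal G$. On $S$, one of $Z_{3R},b_{3R},c_{3R}$ exceeds a third of its threshold. So $S$ has measure $O(n^{-1-2\beta})$. Choose $H\ge\mathbf 1_{\mathcal G^c}$ as in Proposition \ref{prop:var}, vanishing at $t$-distance more than $r'$ from $\mathcal G^c$. Then
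\[
\iint H(\theta,\pi_\theta x)\,d\mu\,d\theta\le\iint_SZ_R\,dt\,d\theta\lesssim n^{-\beta}
\]
by the Cauchy--Schwarz inequality. Proposition \ref{prop:var} gives
\begin{equation}\label{eq:step1}
\E[X^2;\ \mathcal G^c]\lesssim Ln^{-\beta}+1\lesssim1.
\end{equation}

\emph{Step 2: two distant clusters.} We claim that
\begin{equation}\label{eq:step2}
\E\Bigl[\mathbf 1_{\mathcal G}\sum_{V\nsim V'}(X^V)^2(X^{V'})^2\Bigr]\lesssim Ln^{1+8\beta}.
\end{equation}
Fix $u$, and choose a point $x_V$ in each $V$. Let $V\nsim V'$ and $d=|x_V-x_{V'}|$. Both increments are non-zero only if $\theta$ is within $O(s/d)$ of one of the two angles perpendicular to $x_V-x_{V'}$. Near each of these angles we use the coordinates
\[
(y,y')=(t-\pi_\theta x_V,\ t-\pi_\theta x_{V'}),
\]
whose Jacobian is $\asymp d$. Tile the $(y,y')$-plane by squares $I\times I'$ of side $r'$. Call a square \emph{active} if it contains a point $(\theta_*,t_*)$ of $\mathcal G$ at which both increments are non-zero.

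On an active square, $|\theta-\theta_*|\lesssim r'/d$. Put
\[
\Gamma(y)=\int_V\psi\bigl(y-\pi_{\theta_*}(x-x_V)\bigr)\,d\mu(x),
\]
and define $\Gamma'(y')$ in the same way from $V'$. Replacing $\theta$ by $\theta_*$ moves $\pi_\theta(x-x_V)$ by $O(\rho^{-q}r')$. The points $x$ that matter have total measure at most $2RZ_R(\theta_*,t_*)$. Hence on the square
\[
|X^V-\Gamma(y)|+|X^{V'}-\Gamma'(y')|\lesssim\rho^{-q}(r'/r_{k+1})^2n^{1+\beta}\lesssim1.
\]
The bound on $c_R(\theta_*,t_*,u)$ gives $\int_{I'}\Gamma'^2\lesssim r'n^{1+4\beta}$. By Fubini's theorem in the variables $y,y'$,
\begin{equation}\label{eq:square}
\iint_{I\times I'}(X^V)^2(X^{V'})^2\,dt\,d\theta\lesssim n^{1+4\beta}\iint_{I\times I'}\bigl((X^V)^2+1\bigr)\,dt\,d\theta.
\end{equation}

Now fix $V$ and $(\theta,t)$, and consider all $V'$ for which $(\theta,t)$ lies in an active square of $(V,V')$. The line $(\theta,t)$ passes within $O(r')$ of each such $V'$, and of $V$ if there is at least one. Choose the $V'$ for which $d$ is largest, and let $(\theta_*,t_*)$ be the point of $\mathcal G$ in its square. The two lines are within $O(r')$ of each other throughout $B(x_V,2d)$. So, if $A$ is large, all these cylinders $V'$ are counted by $b_R(\theta_*,t_*)$. There are therefore at most $n^{4\beta}$ of them. Summing \eqref{eq:square} over the active squares and over $V'$, and using \eqref{eq:var}, we get $O(n^{1+8\beta}L\mu(V))$. Summing over $V$ proves \eqref{eq:step2}.

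\emph{Step 3: reduction to one cluster.} On $\mathcal G$, at most $n^{4\beta}$ of the $X^V$ are non-zero. Call $V$ \emph{large} if $|X^V|>\Theta n^{-4\beta}$. Let $\mathcal B$ be the event that there are two large cylinders lying in different members of $\mathcal W$. On $\mathcal B$, every $V$ has a large partner $V'\nsim V$. So on $\mathcal G\cap\mathcal B$,
\[
X^2\le n^{4\beta}\sum_V(X^V)^2\le n^{12\beta}\Theta^{-2}\sum_{V\nsim V'}(X^V)^2(X^{V'})^2.
\]
By \eqref{eq:step2}, $\E[X^2;\mathcal G\cap\mathcal B]\lesssim Ln^{22\beta-1}\lesssim1$. On $\mathcal G\setminus\mathcal B$ there is $W\in\mathcal W$ with $|X-X^W|\le\Theta$. If also $|X|>2\Theta$, then $|X^W|>\Theta$ and $|X|\le2|X^W|$. Together with \eqref{eq:step1}, this gives
\begin{equation}\label{eq:step3}
\E[X_k^2;\ |X_k|>2\Theta]\lesssim1+\sum_{W\in\mathcal W}\E[(X_k^W)^2;\ |X_k^W|>\Theta].
\end{equation}

\emph{Step 4: one cluster.} Let $\Psi(x)=(x-\Theta/2)_+^2$. For $x,y\ge0$, the quantity $\Psi(y)-\Psi(x)-\Psi'(x)(y-x)$ is non-negative, and it is at least $(y-x)^2/4$ if $|y-x|>\Theta$. Put $k'=\min\{(i+1)m,N\}$. The martingale property gives
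\[
\sum_{im\le k<k'}\E[(X_k^W)^2;\ |X_k^W|>\Theta]\le4\,\E\,\Psi(M_{k'}^W)\le4\iint_{F_{k'}^W\ge\Theta/2}(F_{k'}^W)^2\,dt\,d\theta.
\]
Define $\Xi$ as in Proposition \ref{prop:ui}, for $W$ and the width $4r_{k'}$. Note that $\log(r_W/r_{k'})\asymp\ell$. We have $F_{k'}^W(\theta,t)\lesssim\Xi(x,\theta)$ whenever $\Phi_{k'}(t-\pi_\theta x)\ne0$. Writing out one factor $F_{k'}^W$ and using \eqref{eq:ui}, we bound the last integral by $O(\mu(W)\,\ell\,n^{-c\beta})$. The sum over $W$ and over the $O(n/\ell)$ epochs is $O(n^{1-c\beta})=O(N)$. In view of \eqref{eq:step3}, this completes the proof.
\end{proof}

\subsection{Projection theorems}
We now follow the characteristic curves of the equation for the Laplace transform of Feller's diffusion \cite{Fel}.

\begin{proposition}\label{prop:laplace}
For each fixed $z>0$, as $\delta=e^{-n}\to0$,
\[
n\int\bigl(1-e^{-zZ_\delta(\theta,t)/n}\bigr)\,dt=\frac{\mu(K)}{1/z+v/2}+o(1)+\varepsilon_n(\theta),
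\]
where the term $o(1)$ is uniform in $\theta$ and $\int|\varepsilon_n|\,d\theta\lesssim(\log n)^{-2}$.
\end{proposition}
\begin{proof}
Constants may depend on $z$. Put $J_k(\theta)=\E_\theta[X_k^2\min\{1,|X_k|/n\}]$. Proposition \ref{prop:jump} and \eqref{eq:var} give
\begin{equation}\label{eq:J}
\sum_{k<N}\int J_k\,d\theta\lesssim N.
\end{equation}
Define
\[
\frac1{\lambda_k}=\frac nz+\frac{vL(N-k)}2,\qquad u_k(\theta)=\E_\theta\bigl[1-e^{-\lambda_kM_k}\bigr].
\]
Fix $k$ and write $\lambda=\lambda_{k+1}\asymp1/n$. Then $\lambda-\lambda_k=vL\lambda^2/2+O(L^2/n^3)$. Apply Taylor's formula first in the parameter and then in $X_k$. The term linear in $X_k$ has integral zero, so
\begin{equation}\label{eq:taylor}
u_{k+1}-u_k=\frac{\lambda^2}{2}\Delta_k+O\Bigl(\frac{J_k}{n^2}+\frac{L^2}{n^3}\Bigr),\qquad
\Delta_k(\theta)=\E_\theta\bigl[e^{-\lambda M_k}(vLM_k-X_k^2)\bigr].
\end{equation}
For $k<p$ we use the bound $\int|\Delta_k|\,d\theta\lesssim L$.

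For $k\ge p$, we replace $e^{-\lambda M_k}$ in $\Delta_k$ by $e^{-\lambda M_{k-p}}$. In the term containing $X_k^2$, the error is at most a constant times
\[
\sum_{i=k-p}^{k-1}\E_\theta\bigl[X_k^2\min\{1,|X_i|/n\}\bigr]\lesssim\sum_{i=k-p}^kJ_i,
\]
as one sees by distinguishing the larger of $|X_i|$ and $|X_k|$. In the other term the error is $vL\,\E_\theta[f(M_k)-f(M_{k-p})]$, where $f(x)=xe^{-\lambda x}$. Since $|f''|\lesssim1/n$ on $[0,\infty)$, the martingale property and \eqref{eq:var} bound its $L^1(d\theta)$ norm by $O(L^2/n)=O(1)$.

Conditioning the new weight on $t_k=t$ gives the function
\[
H(\theta,\cdot)=e^{-\lambda F_{k-p}(\theta,\cdot)}*\varphi_{r_{k-p}}*\cdots*\varphi_{r_{k-1}},
\]
which has Lipschitz constant $O(1/r_{k-p})$. Proposition \ref{prop:var} applies to $H$ multiplied by any sign depending on $\theta$. Thus, up to errors which are $O(1)$ in $L^1(d\theta)$,
\[
\E_\theta[e^{-\lambda M_{k-p}}X_k^2]=\int H(\theta,\pi_\theta x)e_k(x)\,d\mu,\qquad
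vL\,\E_\theta[e^{-\lambda M_{k-p}}M_k]=vL\int H(\theta,\pi_\theta x)\,d\mu.
\]
By \eqref{eq:cesaro}, the right sides differ by $o(L)$, uniformly in $\theta$ and $k$.

Sum \eqref{eq:taylor} over $k$ and use \eqref{eq:J}. We find that $n(u_N-u_0)$ is $o(1)$ plus a function of $L^1(d\theta)$ norm $O(N/n)=O((\log n)^{-2})$. Since $F_0$ is bounded,
\[
nu_0=n\lambda_0\mu(K)+O(1/n)=\frac{\mu(K)}{1/z+v/2}+O(1/n).
\]
This is the assertion with $F_N$ in place of $Z_\delta$.

The difference $F_N-Z_\delta$ is the convolution of $\pi_\theta\mu$ with a kernel of integral zero, size $O(1/\delta)$ and support in $[-\delta,\delta]$. The computation leading to \eqref{eq:var} gives $\iint(F_N-Z_\delta)^2\,dt\,d\theta\lesssim1$. Both functions are supported on $\pi_\theta K(\delta)$, so Theorem \ref{thm:all} gives $\iint|F_N-Z_\delta|\,dt\,d\theta\lesssim n^{-1/2}$. The replacement is therefore absorbed in $\varepsilon_n$.
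\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a rational $a>0$, and put $n_j=(1+a)^j$ and $\delta_j=e^{-n_j}$. The series $\sum_j(\log n_j)^{-2}$ converges. So for almost every $\theta$, the errors in Proposition \ref{prop:laplace} tend to zero along both $\delta_j$ and $4\delta_j$, for all rational $z>0$. Fix such a $\theta$. Since $Z_\delta$ is supported on $\pi_\theta K(\delta)$, letting $z\to\infty$ gives
\begin{equation}\label{eq:lower}
\liminf_jn_j|\pi_\theta K(\delta_j)|\ge2\mu(K)/v.
\end{equation}

For the upper bound, write $\delta=\delta_j$, $\delta'=\delta_{j-1}$ and $n'=n_{j-1}$, and fix a rational $b>0$. Markov's inequality and Proposition \ref{prop:laplace}, again with $z\to\infty$, give
\[
\limsup_jn'\,|\{t:Z_{4\delta'}(\theta,t)\ge bn'\}|\le2\mu(K)/v.
\]
Call $Q\in\cQ(\delta')$ \emph{light} if $Z_{4\delta'}<bn'$ at some point of $\pi_\theta Q(\delta)$. Then $Z_{\delta'}\le4bn'$ throughout $\pi_\theta Q(\delta')$. Hence the total measure of the light cylinders is at most
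\[
\int_{Z_{\delta'}\le4bn'}Z_{\delta'}\,dt\lesssim bn'\int\bigl(e^{-Z_{\delta'}/(bn')}-e^{-2Z_{\delta'}/(bn')}\bigr)\,dt.
\]
By Proposition \ref{prop:laplace}, the right side converges to
\[
b\,\mu(K)\Bigl(\frac1{b/2+v/2}-\frac1{b+v/2}\Bigr)=O(b^2).
\]
By Theorem \ref{thm:upper}, each light cylinder satisfies $|\pi_\theta Q(\delta)|\lesssim\mu(Q)/(an')$ for large $j$. Every point of $\pi_\theta K(\delta)$ either has $Z_{4\delta'}\ge bn'$ or lies in $\pi_\theta Q(\delta)$ for a light $Q$. Therefore
\[
\limsup_jn_j|\pi_\theta K(\delta_j)|\le(1+a)\Bigl(\frac{2\mu(K)}v+\frac{Cb^2}a\Bigr).
\]
Let $b\to0$. The length $|\pi_\theta K(\delta)|$ is monotone in $\delta$, so this bound and \eqref{eq:lower} extend to all $\delta\to0$ with the loss of another factor $1+a$. Letting $a\to0$ gives the limit $2\mu(K)/v=\pi\mathcal H^1(K)/D$ for almost every $\theta$. The statement about Favard length follows from Theorem \ref{thm:all} and dominated convergence.
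\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:yaglom}]
Integrate Proposition \ref{prop:laplace} in $\theta$ and divide by $n\int|\pi_\theta K(\delta)|\,d\theta$, which tends to $2\mu(K)/v$. For a uniformly chosen line meeting $K(\delta)$, the expectation of $e^{-zZ_\delta/n}$ therefore tends to $(1+zv/2)^{-1}$ for every $z>0$. This is the Laplace transform of the exponential distribution with mean $v/2=D/\pi$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ARW1} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Spectral gaps and Fourier decay for self-conformal measures in the plane}, preprint (2024).
\bibitem{ARW2} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.
\bibitem{BKS} S. Baker, O. Khalil and T. Sahlsten, \emph{Fourier decay from $L^2$-flattening}, preprint (2024).
\bibitem{BaV} M. Bateman and A. Volberg, \emph{An estimate from below for the Buffon needle probability of the four-corner Cantor set}, Math. Res. Lett. 17 (2010).
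\bibitem{BF} T. Bedford and A. M. Fisher, \emph{Analogues of the Lebesgue density theorem for fractal sets of reals and integers}, Proc. London Math. Soc. 64 (1992).
\bibitem{BLV} M. Bond, I. {\L}aba and A. Volberg, \emph{Buffon's needle estimates for rational product Cantor sets}, Amer. J. Math. 136 (2014).
\bibitem{BoV} M. Bond and A. Volberg, \emph{Buffon's needle landing near Besicovitch irregular self-similar sets}, Indiana Univ. Math. J. 61 (2012).
\bibitem{BJ} C. Bruce and X. Jin, \emph{Projections of Gibbs measures on self-conformal sets}, arXiv:1801.06468.
\bibitem{CSS} A. Chang, P. Shmerkin and V. Suomala, \emph{Sharp Favard length of random Cantor sets}, arXiv:2512.17753.
\bibitem{Dab} D. D\c{a}browski, \emph{Favard length and quantitative rectifiability}, arXiv:2408.03919.
\bibitem{Dol} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).
\bibitem{DSZ} A. Douady, P. Sentenac and M. Zinsmeister, \emph{Implosion parabolique et dimension de Hausdorff}, C. R. Acad. Sci. Paris 325 (1997).
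\bibitem{Ero} K. I. Ero\u{g}lu, \emph{On planar self-similar sets with a dense set of rotations}, Ann. Acad. Sci. Fenn. Math. 32 (2007).
\bibitem{Fal} K. J. Falconer, \emph{Wavelet transforms and order-two densities of fractals}, J. Statist. Phys. 67 (1992).
\bibitem{FJ} K. J. Falconer and X. Jin, \emph{Exact dimensionality and projections of random self-similar measures and sets}, J. London Math. Soc. 90 (2014).
\bibitem{Fel} W. Feller, \emph{Diffusion processes in genetics}, Proc. Second Berkeley Symp. Math. Statist. Probab. (1951).
\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).
\bibitem{JX} Z. Ji and J. Xie, \emph{Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics}, Forum Math. Pi 11 (2023).
\bibitem{JMMR} K. Jia, L. Mangiapanello, C. Marshall and V. Risner, \emph{Nearly sharp uniform projection bounds and superlinear Vitushkin inequalities for deterministic self-similar sets}, arXiv:2610.22908.
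\bibitem{JS} X. Jin and T. Sahlsten, \emph{Absolute continuity of projections and dimension conservation for self-similar sets and measures}, arXiv:2609.29301.
\bibitem{LMT} I. {\L}aba, A. McDonald and K. Taylor, \emph{Favard length and generalized projections}, arXiv:2607.28793.
\bibitem{Mar} J. M. Marstrand, \emph{Some fundamental geometrical properties of plane sets of fractional dimensions}, Proc. London Math. Soc. 4 (1954).
\bibitem{Mat} P. Mattila, \emph{Orthogonal projections, Riesz capacities, and Minkowski content}, Indiana Univ. Math. J. 39 (1990).
\bibitem{MU} R. D. Mauldin and M. Urba\'nski, \emph{Graph Directed Markov Systems}, Cambridge Univ. Press, 2003.
\bibitem{NPV} F. Nazarov, Y. Peres and A. Volberg, \emph{The power law for the Buffon needle probability of the four-corner Cantor set}, St. Petersburg Math. J. 22 (2011).
\bibitem{OW} H. Oh and D. Winter, \emph{Prime number theorems and holonomies for hyperbolic rational maps}, Invent. Math. 208 (2017).
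\bibitem{PS} Y. Peres and B. Solomyak, \emph{How likely is Buffon's needle to fall near a planar Cantor set?}, Pacific J. Math. 204 (2002).
\bibitem{PU} F. Przytycki and M. Urba\'nski, \emph{Conformal Fractals: Ergodic Theory Methods}, Cambridge Univ. Press, 2010.
\bibitem{Shm} P. Shmerkin, \emph{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. 24 (2014).
\bibitem{VV} D. Vardakis and A. Volberg, \emph{The Buffon's needle problem for random planar disk-like Cantor sets}, arXiv:2205.14559.
\bibitem{Zh} S. Zhang, \emph{The exact power law for Buffon's needle landing near some random Cantor sets}, arXiv:1801.06904.
\end{thebibliography}

\end{document}
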